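\documentclass[a4paper]{amsart}

\usepackage{geometry}
\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\diffto}{\xrightarrow{\ \sim\ }}
\newcommand{\rmap}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sR}{\mathscr{R}}
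\newcommand{\sW}{\mathscr{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sym}{\mathrm{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Poisson cohomology of semisimple Lie algebras]{Localization to closed leaves and the Poisson cohomology of semisimple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We compute the smooth Poisson cohomology of the dual of every real semisimple Lie algebra, in all degrees and as a ring. It is the space of Whitney sections of an explicit constructible sheaf on the adjoint quotient, whose stalks are computed by compact homogeneous spaces.

The computation rests on a localization theorem, which holds for the action Lie algebroid of any rational representation of a real reductive group: a smooth cocycle is exact as soon as its Taylor series along each closed leaf is exact.
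\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Motions along the leaves of a Lie algebroid act trivially on its cohomology, so a class can be read off from any part of the base onto which the rest can be pushed. Frejlich \cite{Fr} develops this principle for transversals. He shows that a transversal carries the cohomology of a small neighborhood, and that the cohomologies of the fibres of a locally trivial submersion by Lie algebroids form a system of local coefficients. Extending \cite{CL}, he also gives hypotheses under which a class is determined by its restriction to one fibre.

These results give no information at a zero of the anchor, where the only transversals are open sets. The basic example is the linear Poisson structure $\pi$ on the dual of a real semisimple Lie algebra $\fg$. Here the invariant polynomials define a map $p:\fg^*\to\R^{\ell}$ which is constant on the leaves. It is not a submersion, and unless $\fg$ is compact it is not proper and its fibres contain leaves which are not closed. The smooth Poisson cohomology $\HH(\fg^*,\pi)$ is known when $\fg$ is compact \cite{Conn,GW}, and M\u{a}rcu\c{t} and Zeiser computed it for $\mathfrak{sl}_2(\R)$ \cite{MZ1} and $\mathfrak{sl}_2(\CC)$ \cite{MZ2}. We know of no published computation for any other noncompact simple Lie algebra.

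In this paper we prove a localization theorem and construct a system of coefficients in this singular situation, and use them to compute $\HH(\fg^*,\pi)$ for every $\fg$.

The localization theorem is not special to Poisson geometry. In Theorems A and B, $G$ is a connected real reductive group with Lie algebra $\fg$ and maximal compact subgroup $K$, and $V$ and $E$ are rational representations (see Section \ref{sec : contraction} for conventions). All finite-dimensional representations of real semisimple Lie algebras are allowed. For a $G$-manifold $M$ we write $A_M=\fg\ltimes M$ for the action Lie algebroid, whose leaves are the orbits. Thus $\HH(A_V;E)$ is the cohomology of $\fg$ with values in $C^{\infty}(V,E)$. Passing to jets of infinite order along a closed leaf $O$ gives the {\bf formal cohomology} $\widehat{\HH}_O(A_V;E)$.

\begin{theoremA}
Taylor expansion along the closed leaves is injective:
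\[
\HH(A_V;E)\hookrightarrow\prod_{O\ \mathrm{closed}}\widehat{\HH}_O(A_V;E).
\]
\end{theoremA}

\begin{theoremB}
The coboundaries are closed in the $C^{\infty}$ topology, so $\HH(A_V;E)$ is a Fr\'echet space. If $v$ is a shortest vector of the closed leaf $O$, with stabilizer $L$ and normal space $N$, then
\[
\widehat{\HH}_O(A_V;E)\simeq\prod_{k\geqslant0}\HH(\fk\oplus\fl,K\cap L;\Sym^kN^*\otimes E).
\]
\end{theoremB}

\noindent See Theorem \ref{thm : localization} and Corollary \ref{cor : closed}. The factors on the right are relative Lie algebra cohomology groups, with $K\cap L$ embedded diagonally, and are computed by finite-dimensional complexes.

It remains to say which families of formal classes occur. The answer uses a concrete form of the Whitney tensor product of Kashiwara and Schapira \cite{KS}. We write $\R[[s-b]]$ for the power series at $b\in\R^{\ell}$, and $\varphi_b$ for the Taylor series at $b$ of a function $\varphi$.

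\begin{definition}\label{def : Whitney}
Let $\sH$ be a sheaf of real vector spaces on $\R^{\ell}$. Its space of {\bf Whitney sections}
\[
\sW(\sH)\subset\prod_{b\in\R^{\ell}}\sH_b\otimes\R[[s-b]]
\]
is spanned by the families $a\otimes\varphi$, where $a$ is a section of $\sH$ over an open semialgebraic set $U$, and $\varphi\in C^{\infty}(\R^{\ell})$ vanishes to infinite order off $U$. Here $a\otimes\varphi$ equals $a_b\otimes\varphi_b$ at $b\in U$, and is zero elsewhere.
\end{definition}

For example, the constant sheaf gives all smooth functions, its extension by zero from $U$ gives the functions which are flat off $U$, and a skyscraper sheaf gives formal power series.

Let now $\fg$ be any real semisimple Lie algebra, and let $X_b$ be the union of the finitely many closed leaves in $p^{-1}(b)$. The spaces $\HH(A_{X_b})$ are the stalks of a constructible sheaf of graded algebras $\sH$ on $\R^{\ell}$, which replaces the local system of \cite{Fr}.

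\begin{theoremC}
Taylor expansion along the closed leaves is an isomorphism of graded algebras
\[
\HH(\fg^*,\pi)\diffto\sW(\sH).
\]
\end{theoremC}

\begin{theoremD}
The stalk $\sH_b\otimes\CC$ is the sum, over the closed leaves $G/L$ in $p^{-1}(b)$, of the cohomology rings of the compact homogeneous spaces
\[
Y_L=(K\times L_u)/(K\cap L),
\]
where $L_u$ is the compact form of $L$. The maps to nearby stalks are induced by inclusions $Y_{L'}\subset Y_L$.
\end{theoremD}

\noindent See Theorems \ref{thm : Poisson} and \ref{thm : stalks} for detailed statements. In particular, $\HH^q(\fg^*,\pi)$ vanishes exactly when the $q$-th Betti numbers of the finitely many $Y_L$ do.

We take from \cite{MZ1,MZ2} the idea of separating a formal part from a flat part, and of treating the latter by a retraction along the leaves, whose singularities are absorbed by flatness. Retractions onto the set of shortest vectors go back to Neeman \cite{Ne}; see \cite{RS} for real groups. In place of a gradient flow we use the minimum of a penalized norm, as in Tikhonov regularization. This contraction is smooth on all of $V$ and semialgebraic in space and time, so the estimates it needs follow from \L ojasiewicz inequalities, however singular the orbit structure is. The use of Nash geometry to control decay is modelled on \cite{AG}. Related results are Luna's theorem on smooth invariants \cite{Lu76}, which concerns degree zero, and the Hausdorff property of the homology of Schwartz spaces for actions with finitely many orbits \cite{AGKL}.

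\vspace{0.2cm}

The sections are arranged as follows.

\vspace{0.1cm}

\noindent\underline{Section \ref{sec : jets}} collects what we need about jets along semialgebraic sets. In \underline{Section \ref{sec : contraction}} we construct the contraction, and show that leaves which are not closed carry no cohomology.

\vspace{0.1cm}

\noindent\underline{Section \ref{sec : families}} arranges the closed leaves into finitely many trivial families, and computes the cohomology along each. Theorems A and B follow in \underline{Section \ref{sec : localization}}.

\vspace{0.1cm}

\noindent The sheaf $\sH$ is built in \underline{Section \ref{sec : sheaf}}, which contains Theorem D. In \underline{Section \ref{sec : Poisson}} we prove Theorem C and give examples.

\section{Jets along semialgebraic sets}\label{sec : jets}

A manifold or map is called {\bf Nash} if it is smooth and semialgebraic. We use freely the Tarski--Seidenberg theorem, decompositions into Nash manifolds, and semialgebraic choice \cite{BCR,vdD}. We also use the following forms of the \L ojasiewicz inequality \cite[\S2.6]{BCR}.
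\begin{enumerate}[L1)]
\item A semialgebraic function of $t$ has at most polynomial growth as $t\to\infty$. If it tends to zero, it is $O(t^{-\theta})$ for some $\theta>0$.
\item Let $\delta\geqslant0$ be continuous and semialgebraic on $\R^n$, with zero set $F$, and let $Z$ be a closed semialgebraic subset of $\R^n\setminus F$. On each bounded part of $Z$, a continuous semialgebraic function on $Z$ is $O(\delta^{-k})$ for some $k$.
\end{enumerate}
A function with the growth in L2 is called {\bf moderate}. A function which is $O(\delta^k)$ for all $k$, on each bounded part of $Z$, is called {\bf rapid}. By L2 these notions depend on $F$ but not on $\delta$.

For $F\subset\R^n$ closed, $I(F)$ denotes the space of smooth functions which are flat (vanish to infinite order) along $F$. The {\bf jet} of $\varphi$ along a set is the family of restrictions of the $\partial^{\alpha}\varphi$ to that set. The next lemma is a classical consequence of Whitney's extension theorem.

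\begin{lemma}\label{lem : Whitney}
Let $S\subset\R^n$ be closed and semialgebraic. A family $f=(f_{\alpha})$ of continuous functions on $S$ is the jet of a smooth function on $\R^n$ in each of the following cases:
\begin{enumerate}[a)]
\item there are smooth functions $\varphi_m$ with $\partial^{\alpha}\varphi_m\to f_{\alpha}$ locally uniformly on $S$, for all $\alpha$;
\item $f$ vanishes on a closed subset $F\subset S$, and is the jet of a smooth function near each point of $S\setminus F$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases, for every rectifiable arc $c$ in $S$ from $x$ to $y$,
\[
f_{\alpha}(y)-f_{\alpha}(x)=\int_c\sum_if_{\alpha+e_i}\,\dd z_i .
\]
In case a) one passes to the limit. In case b) the identity holds on the closure of each interval on which $c$ avoids $F$, and one adds up.

If $c$ has length $\lambda$ and lies in a fixed ball, differentiating $z\mapsto\sum_{|\beta|\leqslant m}f_{\alpha+\beta}(z)(y-z)^{\beta}/\beta!$ along $c$ gives
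\[
R_m:=f_{\alpha}(y)-\sum_{|\beta|\leqslant m}f_{\alpha+\beta}(x)\frac{(y-x)^{\beta}}{\beta!}=O(\lambda^{m+1}).
\]
In a compact semialgebraic set, nearby points $x,y$ are joined by arcs of length $O(|x-y|^{\theta})$, for some $\theta>0$ \cite[Theorem 6.10]{BM}. Given $m_0$, choose $m\geqslant m_0$ with $\theta(m+1)\geqslant m_0+1$. Then both $R_m$ and $R_{m_0}-R_m$ are $O(|x-y|^{m_0+1})$. So Whitney's extension theorem \cite{Wh} applies.
\end{proof}

By a {\bf rapid jet} along a submanifold $Z\subset\R^n\setminus F$ we mean a family of rapid functions $(f_{\alpha})$ on $Z$ which is locally the jet of a smooth function.

\begin{corollary}\label{cor : jets}
Let $F,F_1,F_2\subset\R^n$ be closed and semialgebraic.
\begin{enumerate}[i)]
\item If $Z$ is a closed Nash submanifold of $\R^n\setminus F$, then $I(F)/I(F\cup Z)$ is the space of rapid jets along $Z$.
\item The product of an element of $I(F)$ and a Nash function on $\R^n\setminus F$, extended by zero, lies in $I(F)$.
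\item $I(F_1\cap F_2)=I(F_1)+I(F_2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The derivatives of a function in $I(F)$ are rapid, by Taylor's formula. Conversely, a rapid jet extends continuously by zero to $F\cup Z$, and Lemma \ref{lem : Whitney} b) applies. This proves i). Taking $Z=\R^n\setminus F$ and using L2 gives ii). For iii), given $\varphi\in I(F_1\cap F_2)$, apply Lemma \ref{lem : Whitney} b) to the family which is zero on $F_1$ and is the jet of $\varphi$ on $F_2$.
\end{proof}

\section{Contraction onto the closed leaves}\label{sec : contraction}

Throughout, $G$ is the identity component of a real algebraic subgroup of $\mathrm{SL}_d(\R)$ which is stable under transposition, and its representations are restrictions of finite-dimensional real rational ones. We write $\fg=\fk\oplus\fp$ for the decomposition into skew and symmetric matrices, $K=G\cap\mathrm{SO}(d)$, and $\cP=\exp\fp$ for the set of positive definite symmetric matrices in $G$. Then $K$ is connected and $G=K\cP$.

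We give $V$ an inner product for which $g^T$ acts as the adjoint of $g$ \cite{Mo1}. For $X\in\fp$, the function $t\mapsto|e^{tX}v|^2$ is then convex, and strictly so unless $Xv=0$. Let
\[
\cM=\{v\in V\ |\ |gv|\geqslant|v|\text{ for all }g\in G\}=\{v\in V\ |\ \langle Xv,v\rangle=0\text{ for all }X\in\fp\}
\]
be the set of shortest vectors, and let $p:V\to\R^n$ be given by homogeneous generators of the invariant polynomials. We need three facts from real invariant theory \cite{Lu75,RS}:
\begin{enumerate}[M1)]
\item An orbit is closed exactly when it meets $\cM$, and it then meets $\cM$ in a single $K$-orbit.
\item The function $\mu(v)=\inf_{g\in G}|gv|$ is continuous.
\item The map $p|_{\cM}$ is proper, and each fibre of $p$ contains finitely many closed orbits.
\end{enumerate}

We first make explicit the homotopies given by motions along leaves. Let $M$ be a $G$-manifold and $\cU$ an equivariant vector bundle on it. The complex of $A_M$ with values in $\cU$ is the Chevalley--Eilenberg complex $\Omega(A_M;\cU)=\wedge\fg^*\otimes\Gamma(\cU)$. For a smooth map $\gamma:M\to G$, and for a smooth path $\gamma_t$ of such maps, put
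\begin{align}
(\gamma^*\omega)(v)(\xi_1,\dots,\xi_q)&=\gamma(v)^{-1}\omega(\gamma(v)v)(\xi_1^{\gamma},\dots,\xi_q^{\gamma}),\label{eq : gauge}\\
(h_t\omega)(v)(\xi_2,\dots,\xi_q)&=-\gamma_t(v)^{-1}\omega(\gamma_t(v)v)(\dot\gamma_t(v)\gamma_t(v)^{-1},\xi_2^{\gamma_t},\dots,\xi_q^{\gamma_t}),\label{eq : homotopy}
\end{align}
where $\xi^{\gamma}=\Ad_{\gamma(v)}\xi+\dd_v\gamma(\xi v)\gamma(v)^{-1}$.

\begin{lemma}\label{lem : gauge}
The operator $\gamma^*$ commutes with $\dd$, and $\partial_t\gamma_t^*=\dd h_t+h_t\dd$. Moreover, $\gamma_1^*\gamma_2^*=\gamma_3^*$ for $\gamma_3(v)=\gamma_2(\gamma_1(v)v)\gamma_1(v)$.
\end{lemma}
\begin{proof}
To $\omega$ and $v\in M$ attach the $\cU_v$-valued differential form on $G$
\begin{equation}\label{eq : forms}
\omega^v_g(\xi_1g,\dots,\xi_qg)=(-1)^qg^{-1}\omega(gv)(\xi_1,\dots,\xi_q).
\end{equation}
These forms determine $\omega$, and $(\dd\omega)^v=\dd(\omega^v)$. Formula \eqref{eq : gauge} says that $(\gamma^*\omega)^v$ is the pullback of $\omega^v$ under the map $g\mapsto\gamma(gv)g$. Likewise $(h_t\omega)^v$ is the integrand of the de Rham homotopy operator for the corresponding path of maps $G\to G$. The assertions are thus the usual ones for differential forms.
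\end{proof}

Our maps $\gamma$ will come from the following minimization problem.

\begin{lemma}\label{lem : minimum}
Let $H\subset G$ be a closed semialgebraic subgroup with $H=(H\cap K)\cP_H$, where $\cP_H=\exp(\mathfrak{h}\cap\fp)$. For $a\in G$, $v\in V$ and $t\geqslant0$, the function
\[
\cP_H\rmap\R,\qquad Q\longmapsto\tr(a^TQa)+t\langle Qv,v\rangle
\]
has a unique minimum point, which is a Nash function of $(a,v,t)$.
\end{lemma}
\begin{proof}
The set $\cP_H=H\cap\cP$ is a Nash manifold, closed in the space of matrices since its elements have determinant one. So the function is proper. Any two points of $\cP_H$ are joined by a curve $s\mapsto Q^{1/2}e^{sX}Q^{1/2}$ with $X\in\mathfrak{h}\cap\fp$, and every tangent vector is the velocity of such a curve. Along it the second summand is convex, and the first has positive second derivative if $X\neq0$. Hence there is exactly one critical point, and it is a nondegenerate minimum. It is smooth in the parameters by the implicit function theorem, and its graph is semialgebraic.
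\end{proof}

\begin{proposition}[Contraction]\label{pro : contraction}
There is a Nash map $V\times[0,\infty)\to\cP$, $(v,t)\mapsto\gamma_t(v)$, with $\gamma_0=1$, such that for every $R>0$:
\begin{enumerate}[a)]
\item $|\gamma_t(v)v|\leqslant|v|$;
\item each derivative of $\gamma_t(v)^{\pm1}$ is bounded on $|v|\leqslant R$ by a polynomial in $t$;
\item if $F'\subset F$ are closed invariant semialgebraic subsets of $V$, and every closed orbit in $F$ lies in $F'$, then there are $C,\theta>0$ with
\[
\dist(\gamma_t(v)v,F')\leqslant Ct^{-\theta},\qquad v\in F,\quad|v|\leqslant R,\quad t\geqslant1.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\gamma_t(v)^2$ be the minimum point in Lemma \ref{lem : minimum}, for $H=G$ and $a=1$. On $\cP$ we have $\tr Q\geqslant d$, with equality only at $Q=1$; so $\gamma_0=1$. Comparison with $Q=g^Tg$ gives
\begin{equation}\label{eq : compare}
t|\gamma_t(v)v|^2+d\leqslant t|gv|^2+\tr(g^Tg),\qquad g\in G,
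\end{equation}
and $g=1$ yields a). The maximum over $|v|\leqslant R$ of the norm of a derivative is a continuous semialgebraic function of $t$, so b) follows from L1.

For c), the supremum over $v$ of the left side is a bounded semialgebraic function of $t$. By L1 it suffices to show that it tends to zero. Consider sequences $t_m\to\infty$ and $v_m\to v$ in $F$, such that $w_m=\gamma_{t_m}(v_m)v_m$ converges to some $w\in F$. Dividing \eqref{eq : compare} by $t_m$ and passing to the limit gives $|w|\leqslant|gv|$ for all $g$. By M2,
\[
|w|\leqslant\mu(v)=\lim\mu(v_m)=\lim\mu(w_m)=\mu(w).
\]
So $w\in\cM$, its orbit is closed, and $w\in F'$. The claim follows by a) and compactness.
\end{proof}

Until the end of Section \ref{sec : localization}, functions on $V$ take values in $E$. If $F\subset V$ is closed and invariant, then $I(F)$ is a $\fg$-module.

\begin{proposition}\label{pro : acyclic}
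Let $F'\subset F$ be closed invariant semialgebraic subsets of $V$, such that every closed orbit in $F$ lies in $F'$. Then $\HH(\fg;I(F')/I(F))=0$.
\end{proposition}
\begin{proof}
Let $\omega$ be a cochain which is flat along $F'$, and for which $\dd\omega$ is flat along $F$. Apply Lemma \ref{lem : gauge} to the contraction. Since $F$ and $F'$ are invariant, $h_t\omega$ is flat along $F'$ and $h_t\dd\omega$ is flat along $F$. Hence, as jets along $F$,
\begin{equation}\label{eq : finite time}
\gamma_T^*\omega-\omega=\dd\int_0^Th_t\omega\,\dd t .
\end{equation}

Let $v\in F$ with $|v|\leqslant R$. By \eqref{eq : gauge}, \eqref{eq : homotopy} and Proposition \ref{pro : contraction} b), a derivative of $\gamma_t^*\omega$ or $h_t\omega$ at $v$ is bounded by a polynomial in $t$, times a finite sum of norms of derivatives of $\omega$ at $\gamma_t(v)v$. By a) and c) of that proposition and flatness, the latter are $O(t^{-k})$ for all $k$, uniformly in $v$.

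So as $T\to\infty$ the jet of $\gamma_T^*\omega$ along $F$ tends to zero, and that of $\int_0^Th_t\omega\,\dd t$ converges locally uniformly. By Lemma \ref{lem : Whitney} a), the limit is the jet of a smooth cochain $\eta$, which is flat along $F'$. By \eqref{eq : finite time}, $\omega+\dd\eta$ is flat along $F$.
\end{proof}

\section{Families of closed leaves}\label{sec : families}

\begin{lemma}\label{lem : stabilizers}
The stabilizer $L$ of a point $v\in\cM$ satisfies $L=(K\cap L)\exp(\fl\cap\fp)$, and so is stable under transposition. These stabilizers fall into finitely many $K$-conjugacy classes.
\end{lemma}
\begin{proof}
If $ke^Xv=v$, the convex function $|e^{tX}v|^2$ is minimal at both $t=0$ and $t=1$. So $Xv=0$ and $kv=v$. This proves the first assertion. It follows that the orthogonal complement of an $L$-stable subspace is $L$-stable; in particular, so is $N=(\fg v)^{\perp}$.

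Every point near $v$ is conjugate to $v+w$, with $w\in N$ small. The map $\fg\to V/N$, $\xi\mapsto\xi(v+w)$, vanishes on $\fl$ and is injective on $\fl^{\perp}$. So the isotropy algebra of $v+w$ is contained in $\fl$. Therefore the $G$-conjugacy class of the isotropy algebra is locally constant on each semialgebraic subset of $\cM$ where its dimension is constant, and only finitely many classes occur.

If $\fl$ and $\Ad(ke^X)\fl$ are both stable under transposition, then $\Ad(e^{X})\fl=\Ad(e^{-X})\fl$. So the positive operator $\Ad(e^{2X})$ preserves $\fl$, and hence so does its square root $\Ad(e^X)$. Thus the isotropy algebras fall into finitely many $K$-conjugacy classes. For fixed $\fl$, the group $K\cap L$ is a stabilizer for the linear action of the compact group $N_K(\fl)$ on $V$, and such an action has finitely many orbit types.
\end{proof}

Fix $v\in\cM$, with stabilizer $L$. Let $O=G/L$, with base point $o$, and let $O_c=Ko$. Let $U$ be an $L$-stable subspace of a representation of $G$. Then $\cU=G\times_LU$ is an equivariant Nash subbundle of a trivial bundle on $O$. The following lemma is an explicit version, for the transversal $O_c\subset O$, of \cite[Theorem B]{Fr}. We regard $k\in K$ as a constant map to $G$, and write $\Av=\int_Kk^*\dd k$.

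\begin{lemma}\label{lem : one leaf}
There is a Nash map $\kappa:O\to\cP$ such that $\kappa(y)y\in O_c$, $\kappa(ky)=k\kappa(y)k^{-1}$ for $k\in K$, and $\kappa=1$ on $O_c$. The operator $\Pi=\kappa^*\Av$ on $\Omega(A_O;\cU)$ is a projection, homotopic to the identity. Its image $C_U$ is a finite-dimensional complex of Nash cochains, with
\[
\HH(C_U)\simeq\HH(\fk\oplus\fl,K\cap L;U).
\]
\end{lemma}
\begin{proof}
For $y=go$ and $P\in\cP$, we have $P^{1/2}y\in O_c$ exactly when $g^TPg\in\cP_L$. By Lemma \ref{lem : minimum}, with $H=L$, $a=g^{-1}$ and $t=0$, there is a unique such $P$ of least trace, and it is a Nash function of $y$. Put $\kappa(y)=P^{1/2}$. The three properties follow from the definition and from uniqueness.

By Lemma \ref{lem : gauge}, $\kappa^*$ is a projection which commutes with $\Av$, and the path $\kappa^t$, $0\leqslant t\leqslant1$, makes it homotopic to the identity. So is $\Av$: choose logarithms $X_k\in\fk$ of the elements $k\in K$, bounded and measurable in $k$, and integrate over $K$ the homotopies given by the paths $e^{tX_k}$.

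By \eqref{eq : gauge}, $\kappa^*\omega$ depends only on the values of $\omega$ along $O_c$. If $\omega$ is $K$-invariant, these form a Nash section over $O_c$, determined by $\omega(o)$. So $\Pi\omega$ is a Nash cochain, which depends linearly on the vector $(\Av\omega)(o)$.

Finally, \eqref{eq : forms} identifies cochains $\omega$ with the $L$-equivariant $U$-valued forms $\omega^o$ on $G$. There $k^*$ is left translation, and $\kappa^*$ is pullback under a $(K\times L)$-equivariant retraction of $G$ onto $KL\simeq(K\times L)/(K\cap L)$. So restriction identifies $C_U$ with the complex of $(K\times L)$-equivariant forms on $KL$, which is the relative Lie algebra complex.
\end{proof}

We now let the leaf vary.

\begin{definition}
A connected Nash submanifold $B\subset\R^n$ is {\bf admissible} if there are finitely many Nash maps $\sigma_j:B\to\cM$ (possibly none), with $p\sigma_j=\id$, such that:
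\begin{enumerate}[a)]
\item for each $b\in B$, the orbits $G\sigma_j(b)$ are distinct, and are all the closed orbits in $p^{-1}(b)$;
\item the stabilizer $L_j$ of $\sigma_j(b)$ does not depend on $b$;
\item there are $L_j$-stable subspaces $W_j\subset V$ and Nash families of $L_j$-equivariant linear isomorphisms
\[
\tau_{j,b}:W_j\diffto\big(\fg\sigma_j(b)+\dd\sigma_j(T_bB)\big)^{\perp},\qquad b\in B.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem : chain}
There is a chain $\varnothing=S_0\subset S_1\subset\dots\subset S_m=\R^n$ of closed semialgebraic sets in which every $S_i\setminus S_{i-1}$ is admissible. A given semialgebraic set can be required to be a union of these pieces.
\end{lemma}
\begin{proof}
Let $S\neq\varnothing$ be closed and semialgebraic. By induction on dimension, it suffices to remove from $S$ a closed semialgebraic subset of smaller dimension, in such a way that the connected components of the rest are admissible. We may also remove the relative boundary of the given set.

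By Lemma \ref{lem : stabilizers} and semialgebraic choice, there is a semialgebraic set $\Sigma\subset\cM$ which meets each $K$-orbit in $\cM$ once, and whose points have only finitely many distinct stabilizers. By M1 and M3, $\Sigma$ meets each closed orbit once and $p|_{\Sigma}$ has finite fibres. After a removal as above, each component $B$ is therefore a Nash manifold, over which $\Sigma$ is a disjoint union of images of Nash sections satisfying a) and b).

The sum $\fg\sigma_j(b)+\dd\sigma_j(T_bB)$ is direct, because $p$ is invariant and $p\sigma_j=\id$. It is $L_j$-stable, so its complements form a Nash bundle of $L_j$-stable subspaces. Orthogonal projection between nearby fibres is an equivariant isomorphism, so all fibres are isomorphic to one of them, $W_j$. Choose isomorphisms semialgebraically. They are Nash after a further removal.
\end{proof}

For the rest of this section, $S'\subset S$ are closed semialgebraic subsets of $\R^n$ with $B=S\setminus S'$ admissible, and $F'=p^{-1}(S')$. Rapid and moderate refer to $S'$ in $\R^n$, and to $F'$ in $V$. We measure them with a function $\delta$ on $\R^n$, and with $\delta\circ p$. Fix $j$ and drop it from the notation. The equivariant Nash map
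\[
\psi:G\times_L(B\times W)\rmap V,\qquad[g,b,w]\longmapsto g(\sigma(b)+\tau_bw)
\]
is a local diffeomorphism along the zero section $O\times B$, and is injective on it.

\begin{lemma}\label{lem : closed}
The map $\psi$ embeds $O\times B$ as a closed Nash submanifold $Z$ of $V\setminus F'$.
\end{lemma}
\begin{proof}
We check properness. If $g_m\sigma(b_m)$ converges in $V\setminus F'$, then $b_m$ converges in $B$. By Mostow's decomposition $G=K\exp(\fp\cap\fl^{\perp})L$ \cite{Mo2}, we may take $g_m=k_me^{X_m}$ with $X_m\in\fp\cap\fl^{\perp}$. For unit vectors $X$ in this space and $b$ in a compact subset of $B$, the difference $|e^X\sigma(b)|^2-|\sigma(b)|^2$ has a positive lower bound $c$. By convexity, $|e^{X_m}\sigma(b_m)|^2\geqslant c|X_m|$ when $|X_m|\geqslant1$. So the $X_m$ are bounded.
\end{proof}

Let $\sR(Z;\cU)$ be the space of smooth sections of $\cU$ over $Z=O\times B$ which are rapid, together with all their iterated derivatives along Nash vector fields. Define the space of functions $\sR(B)$ in the same way. The tangent bundles of $Z$ and $B$ are spanned by finitely many Nash vector fields, namely the orthogonal projections of the coordinate fields.

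\begin{proposition}\label{pro : family}
The inclusion $C_U\otimes\sR(B)\subset\wedge\fg^*\otimes\sR(Z;\cU)$ is a homotopy equivalence. Hence restriction to the leaves $O\times\{b\}$ gives an isomorphism
\[
\HH(\fg;\sR(Z;\cU))\simeq\HH(A_O;\cU)\otimes\sR(B).
\]
\end{proposition}
\begin{proof}
The inclusion holds because Nash functions on $Z$ are moderate and $p$ preserves boundedness. Let the operators of Lemma \ref{lem : one leaf} and their homotopies act on cochains over $O\times B$, with $b$ as a parameter. We claim that they preserve $\wedge\fg^*\otimes\sR(Z;\cU)$. This is clear for $\Av$ and its homotopy, since $K$ is compact.

Consider the path $\kappa^t$. For $v=(y,b)\in Z$, the vector $\kappa(y)v$ lies in $K\sigma(b)\subset\cM$. So the convex function $t\mapsto|\kappa(y)^tv|^2$ is minimal at $t=1$, and
\begin{equation}\label{eq : ball}
|\kappa(y)^tv|\leqslant|v|,\qquad p(\kappa(y)^tv)=p(v),\qquad 0\leqslant t\leqslant1.
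\end{equation}
By Cauchy's integral formula, each derivative of the maps $P\mapsto P^{\pm t}$ and $P\mapsto\log P$ on positive definite matrices is bounded by a polynomial in $\|P\|$ and $\|P^{-1}\|$, uniformly in $t\in[0,1]$. Since $\kappa$ is Nash, $\kappa^{\pm t}$, $\log\kappa$ and all their derivatives along Nash vector fields are moderate on $Z$, uniformly in $t$. Thus a derivative of \eqref{eq : gauge} or \eqref{eq : homotopy} at $v$ is a finite sum of moderate functions, multiplied by derivatives of $\omega$ at $\kappa(y)^tv$. The latter are rapid functions of $v$ by \eqref{eq : ball}, uniformly in $t$. This proves the claim.

So $\Pi$ is a projection of $\wedge\fg^*\otimes\sR(Z;\cU)$ which is homotopic to the identity, and it fixes $C_U\otimes\sR(B)$. By M3, $\sigma$ takes bounded subsets of $B$ to bounded subsets of $V$. So the components of $b\mapsto(\Av\omega)(o,b)$ lie in $\sR(B)$, and the image of $\Pi$ is $C_U\otimes\sR(B)$.
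\end{proof}

\begin{corollary}\label{cor : family}
Let $\cU_k=G\times_L(\Sym^kW^*\otimes E)$. Taylor expansion along $W$ in the chart $\psi$ gives
\[
\HH(\fg;I(F')/I(F'\cup Z))\simeq\prod_{k\geqslant0}\HH(A_O;\cU_k)\otimes\sR(B).
\]
\end{corollary}
\begin{proof}
By Borel's lemma, expansion identifies jets $f$ along $Z$ with sequences $(f_k)$ of sections of the $\cU_k$ over $O\times B$. This identification is $\fg$-equivariant, because $\psi$ is equivariant and $G$ acts linearly on the fibres $W$.

Since $\psi$ is a Nash local diffeomorphism along $Z$, the derivatives of the $f_k$ are finite linear combinations of the components of $f$, and conversely, with coefficients which are Nash on $Z$ and therefore moderate. By Corollary \ref{cor : jets} i),
\[
I(F')/I(F'\cup Z)\simeq\prod_k\sR(Z;\cU_k).
\]
As $W$ has an $L$-stable complement, $\Sym^kW^*\otimes E$ is an $L$-stable subspace of $\Sym^kV^*\otimes E$, and Proposition \ref{pro : family} applies.
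\end{proof}

\section{Localization}\label{sec : localization}

Recall that $\widehat{\HH}_O(A_V;E)=\HH(\fg;C^{\infty}(V,E)/I(O))$. We call a cocycle {\bf formally exact} along $O$ if its class in this space is zero.

\begin{proposition}\label{pro : step}
Let $S'\subset S$ be closed semialgebraic sets with $B=S\setminus S'$ admissible. A cocycle which is flat along $p^{-1}(S')$, and formally exact along each closed leaf in $p^{-1}(B)$, is cohomologous to one which is flat along $p^{-1}(S)$.
\end{proposition}
\begin{proof}
Let $c$ be the cocycle, and $F'=p^{-1}(S')$. The closed leaves in $p^{-1}(B)$ form the disjoint closed submanifolds $Z_j$ of $V\setminus F'$ given by Lemma \ref{lem : closed}. Put $F''=F'\cup\bigcup_jZ_j$.

Fix $j$. For each $b\in B$, pull a formal primitive along $G\sigma_j(b)$ back to $G\times_{L_j}(\{b\}\times W_j)$. This shows that every Taylor coefficient $c_k$ is exact on every leaf of $Z_j$. By Corollary \ref{cor : family}, the class of $c$ in $\HH(\fg;I(F')/I(F'\cup Z_j))$ vanishes. By Corollary \ref{cor : jets} i), $I(F')/I(F'')$ is the direct sum of these modules. So after subtracting a coboundary we may assume that $c$ is flat along $F''$.

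Every closed orbit in $p^{-1}(S)$ lies in $F''$. Proposition \ref{pro : acyclic} therefore allows us to subtract a further coboundary and make $c$ flat along $p^{-1}(S)$.
\end{proof}

\begin{theorem}[Localization to closed leaves]\label{thm : localization}
A cocycle in $\Omega(A_V;E)$ is exact if and only if it is formally exact along every closed leaf.
\end{theorem}
\begin{proof}
The condition is clearly necessary, and it depends only on the cohomology class. If it holds, apply Proposition \ref{pro : step} successively to the sets in the chain of Lemma \ref{lem : chain}. We obtain a cohomologous cocycle which is flat along $p^{-1}(S_m)=V$, and so is zero.
\end{proof}

\begin{corollary}\label{cor : closed}
The coboundaries form a closed subspace of $\Omega(A_V;E)$. For $v\in\cM$, with orbit $O$, stabilizer $L$ and normal space $N=(\fg v)^{\perp}$,
\[
\widehat{\HH}_O(A_V;E)\simeq\prod_{k\geqslant0}\HH(\fk\oplus\fl,K\cap L;\Sym^kN^*\otimes E).
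\]
\end{corollary}
\begin{proof}
The formula is Corollary \ref{cor : family} for $S'=\varnothing$ and $B=\{p(v)\}$, combined with Lemma \ref{lem : one leaf}. A cocycle $c$ is thus formally exact along $O$ exactly when each $\Pi c_k$ is exact in a finite-dimensional complex. The maps $c\mapsto\Pi c_k$ are continuous, so this is a closed condition. By Theorem \ref{thm : localization}, the space of coboundaries is an intersection of closed subspaces.
\end{proof}

\section{The sheaf of local coefficients}\label{sec : sheaf}

From now on $\fg$ is real semisimple, $G$ is its connected adjoint group, $V=\fg$ and $E=\R$. The inner product comes from a Cartan involution, and $p:\fg\to\R^{\ell}$ consists of algebraically independent generators of the invariants. We identify $\fg^*$ with $\fg$ by the Killing form. The cotangent Lie algebroid of $\pi$ is then $A_{\fg}$, so
\[
\HH(\fg^*,\pi)=\HH(A_{\fg}).
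\]

The closed leaves are the orbits of semisimple elements. The set $X_b$ of semisimple elements of $p^{-1}(b)$ consists of the real points of one orbit of the complex adjoint group $G_{\CC}$. It is nonempty exactly when $b$ lies in $p(\fg)=p(\cM)$, a closed set by M3.

Let $x\in\fg$ be semisimple, with centralizers $\fl\subset\fg$ and $L_{\CC}\subset G_{\CC}$. The group $L_{\CC}$ is connected. Let $p_{\fl}:\fl\to\R^{\ell}$ consist of linear coordinates on the centre $\fz$ of $\fl$, and of basic invariants of $[\fl,\fl]$. There are polynomial maps $u$ and $\Delta$ such that
\[
p(w)=u(p_{\fl}(w)),\qquad\det(\ad_w|_{\fg/\fl})=\Delta(p_{\fl}(w)),\qquad w\in\fl.
\]
The slice theorem \cite{Lu73} takes the following classical form for the adjoint representation. The map $u$ is \'etale on $\{\Delta\neq0\}\subset\CC^{\ell}$, and $[g,w]\mapsto(gw,p_{\fl}(w))$ is an isomorphism
\begin{equation}\label{eq : slice}
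G_{\CC}\times_{L_{\CC}}\{w\in\fl_{\CC}\ |\ \Delta(p_{\fl}(w))\neq0\}\diffto\{(y,c)\in\fg_{\CC}\times\CC^{\ell}\ |\ p(y)=u(c),\ \Delta(c)\neq0\}.
\end{equation}

Let $U'\subset\R^{\ell}$ be an open semialgebraic neighborhood of $p_{\fl}(x)$, on which $\Delta\neq0$ and $u$ is injective, and put $U=u(U')$. By \eqref{eq : slice}, each $y\in p^{-1}(U)$ equals $gw$ for a unique $[g,w]$ with $p_{\fl}(w)\in U'$. By uniqueness, $gx$ is real. We obtain a $G$-equivariant Nash retraction
\[
r:p^{-1}(U)\rmap X_{p(x)},\qquad r(y)=gx,
\]
which we call a {\bf slice retraction}.

Write $b=p(x)$. For $p(y)$ close to $b$, the point $r(y)$ is the only $x'\in X_b$ which commutes with $y$ and for which $\ad(y-x')$ has small eigenvalues. Indeed, for $w\in\fl_{\CC}$, the point $p_{\fl}(w)$ is close to $p_{\fl}(x)$ exactly when $\ad(w-x)$ has small eigenvalues. So over small neighborhoods of $b$ the retraction depends only on $b$, and we denote it by $r_b$.

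\begin{lemma}\label{lem : transitive}
If $r$ is a slice retraction defined over $U$ and $b'\in U$, then $r\circ r_{b'}=r$ over a neighborhood of $b'$.
\end{lemma}
\begin{proof}
Let $p(y)$ be close to $b'$, and write $r_{b'}(y)=gw$ with $p_{\fl}(w)\in U'$. Since $\Delta(p_{\fl}(w))\neq0$, the centralizer of $w$ lies in $\fl_{\CC}$. So $w'=g^{-1}y$ lies in $\fl_{\CC}$. The semisimple part of $w'$ lies in a Cartan subalgebra with $w$, and is close to $w$ there. Hence $p_{\fl}(w')$ is close to $p_{\fl}(w)$. It is therefore the image of $p(y)$ under the local inverse of $u$, and lies in $U'$. Thus $r(y)=gx=r(r_{b'}(y))$.
\end{proof}

\begin{definition}
The {\bf sheaf of local coefficients} $\sH$ on $\R^{\ell}$ has stalks $\sH_b=\HH(A_{X_b})$. The local section through $\alpha\in\sH_b$ is $b'\mapsto(r_b|_{X_{b'}})^*\alpha$.
\end{definition}

By Lemma \ref{lem : transitive}, two such local sections which agree at a point agree near it, so this defines a sheaf of graded algebras. The same lemma shows that any slice retraction $r:p^{-1}(U)\to X_b$ turns $\alpha\in\sH_b$ into a section $r^*\alpha\in\sH(U)$.

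\begin{lemma}\label{lem : formal}
For each $b$, the assignment $\alpha\otimes\varphi\mapsto(\varphi\circ p)\,r_b^*\alpha$ is an isomorphism of graded algebras
\[
\sH_b\otimes\R[[s-b]]\diffto\bigoplus_{O\subset X_b}\widehat{\HH}_O(A_{\fg}).
\]
\end{lemma}
\begin{proof}
Let $O=Gx$, with stabilizer $L$. In the chart $G\times_L\fl\to\fg$, $[g,w]\mapsto g(x+w)$, the map $r_b$ is the bundle projection, and jets along $O$ are sequences of sections of the bundles $G\times_L\Sym^k\fl^*$. Decompose
\[
\Sym^k\fl^*=(\Sym^k\fl^*)^{\fl}\oplus\fl\cdot\Sym^k\fl^*.
\]
The group $L\subset L_{\CC}$ acts trivially on the first summand. The second is a sum of nontrivial simple modules of the reductive Lie algebra $\fl$, so its $\fl$-cohomology vanishes. By the Hochschild--Serre spectral sequence for the isotropy bundle of the transitive Lie algebroid $A_O$, it contributes nothing. Hence
\[
\widehat{\HH}_O(A_{\fg})=\HH(A_O)\otimes\prod_k(\Sym^k\fl^*)^{\fl}.
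\]
The last factor is the ring of power series in $p_{\fl}-p_{\fl}(x)$. Since $u$ is \'etale at $p_{\fl}(x)$, it is also the ring of power series in $p-b$.
\end{proof}

Taylor expansion therefore defines a homomorphism of graded algebras
\[
\mathrm{T}=(\mathrm{T}_b):\HH(\fg^*,\pi)\rmap\prod_{b\in\R^{\ell}}\sH_b\otimes\R[[s-b]].
\]

\begin{proposition}\label{pro : tube}
Let $S'\subset S$ be closed semialgebraic sets, with $B=S\setminus S'$ admissible and contained in $p(\fg)$. There is a slice retraction $r:p^{-1}(U)\to X$, with $B\subset U\subset\R^{\ell}\setminus S'$, such that for any basis $(\alpha_i)$ of $\HH(A_X)$:
\begin{enumerate}[a)]
\item the sections $r^*\alpha_i$ trivialize $\sH|_B$;
\item if $c$ is a cocycle which is flat along $p^{-1}(S')$, there are $\varphi_i\in I(\R^{\ell}\setminus U)$ such that $\mathrm{T}[c]=\sum_ir^*\alpha_i\otimes\varphi_i$ at all points of $B$.
\end{enumerate}
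In particular, $\sH$ is constructible.
\end{proposition}
\begin{proof}
Fix $b_0\in B$, and use the notation above with $x=\sigma_1(b_0)$ and $X=X_{b_0}$. All $\sigma_1(b)$ are semisimple with centralizer $\fl$. So $e=p_{\fl}\sigma_1$ is a Nash section of $u$ over $B$, with values in $\{\Delta\neq0\}$.

Choose a continuous semialgebraic retraction $\rho$ of an open semialgebraic neighborhood $D\subset\R^{\ell}\setminus S'$ of $B$ onto $B$. Let $U'$ be the interior of the set of $c\in u^{-1}(D)$ such that $\Delta(c)\neq0$, and $c$ is strictly closer to $e(\rho(u(c)))$ than any other point of its $u$-fibre. Then $u$ is injective on $U'$. Since $u$ is injective near each $e(b)$, the set $U'$ contains $e(B)$. Let $r$ be the corresponding slice retraction.

For $b\in B$, the map $r$ sends $g\sigma_1(b)\in X_b$ to $gx$, where $g\in G_{\CC}$. Both $X_b$ and $X$ are identified in this way with the real points of $G_{\CC}/L_{\CC}$. So $r:X_b\to X$ is an equivariant diffeomorphism, which proves a). The stalks are finite-dimensional by Lemma \ref{lem : one leaf}, so constructibility follows from Lemma \ref{lem : chain}.

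For b), fix $j$, and now let $\sigma$, $L$, $\fl$, $W$, $Z$, $p_{\fl}$ and $u$ refer to $\sigma_j$. The point $r(\sigma(b))$ has centralizer $\fl$, so it lies in the finite set $X\cap\fz$, and is independent of $b$. We use it to identify $O=G/L$ with an orbit in $X$. As $\fl$ is stable under transposition, $(\fg\sigma(b))^{\perp}=\fl$, and so $\tau_bW\subset\fl$. By Lemma \ref{lem : transitive}, near the zero section $r\circ\psi$ is the projection onto $O$.

The module $W$ is isomorphic to a direct summand of $\fl$. So, as in Lemma \ref{lem : formal}, only the trivial $L$-modules $(\Sym^kW^*)^{\fl}$ contribute in Corollary \ref{cor : family}. The class of the jet of $c$ along $Z$ is therefore a finite sum of terms $f\cdot r^*\alpha$, where $\alpha\in\HH(A_O)\subset\HH(A_X)$ and $f$ is a $G$-invariant rapid jet along $Z$.

It remains to write such an $f$ as $\varphi\circ p$, with $\varphi\in I(\R^{\ell}\setminus U)$. Restrict $f$ to $\fl=\fz\oplus[\fl,\fl]$, and expand it as a power series in the basic invariants of $[\fl,\fl]$. The coefficients are jets on $\fz$ along $\sigma(B)$, obtained from $f$ by differential operators with constant coefficients. So $f|_{\fl}=\varphi'\circ p_{\fl}$ for a jet $\varphi'$ along $p_{\fl}\sigma(B)$, whose components are rapid functions of $b$. The derivatives along $B$ of the local inverse of $u$ are Nash, so $\varphi=\varphi'\circ u^{-1}$ is a rapid jet along $B$. The invariant jets $f$ and $\varphi\circ p$ agree on $\fl$, hence are equal.

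Finally, the closure of $B$ meets $\R^{\ell}\setminus U$ only in $S'$. So $\varphi$ extends continuously by zero to $\R^{\ell}\setminus U$, and by Lemma \ref{lem : Whitney} b) it is the jet of an element of $I(\R^{\ell}\setminus U)$. Summing over $j$ proves b).
\end{proof}

Let $G_u\subset G_{\CC}$ be the compact form with Lie algebra $\fk+i\fp$. For $x\in\cM$ with stabilizer $L$, the group $L_u=L_{\CC}\cap G_u$ is compact and connected, has Lie algebra $(\fl\cap\fk)+i(\fl\cap\fp)$, and contains $K\cap L$. Put $Y_L=(K\times L_u)/(K\cap L)$.

\begin{theorem}[Stalks and their maps]\label{thm : stalks}
Let $x\in\cM\cap X_b$ have stabilizer $L$ and orbit $O$.
\begin{enumerate}[i)]
\item The summand $\HH(A_O)$ of $\sH_b$ is $\HH(\fk\oplus\fl,K\cap L)$, and its complexification is $\HH(Y_L;\CC)$.
\item If $b'$ is near $b$, each orbit $O'\subset X_{b'}$ with $r_b(O')=O$ contains a point $x'\in\cM$ with $r_b(x')=x$. Its stabilizer $L'$ lies in $L$, and the complexification of $r_b^*:\HH(A_O)\to\HH(A_{O'})$ is restriction to $Y_{L'}\subset Y_L$.
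\item If $x$ is regular, then $Y_L$ has the cohomology of the product of $K$ with a torus of dimension $\dim(\fl\cap\fp)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first assertion of i) is Lemma \ref{lem : one leaf}. The relative complex has the same complexification as the complex of invariant forms on $Y_L$, which computes $\HH(Y_L)$ since $K\times L_u$ is compact and connected.

For ii), the set $O'\cap r_b^{-1}(x)$ is a closed $L$-orbit in $\fl$. Let $x'$ be a shortest vector in it. Then $\langle[X,x'],x'\rangle=0$ for $X\in\fl\cap\fp$. The same holds for $X\in\fl^{\perp}\cap\fp$, because $[\fl^{\perp},\fl]\subset\fl^{\perp}$. So $x'\in\cM$, and $r_b|_{O'}$ is the projection $G/L'\to G/L$. Pullback under this projection does not change the form on $G$ attached to a cochain. The isomorphisms of Lemma \ref{lem : one leaf} restrict $K$-invariant forms to $KL$ and to $KL'\subset KL$. So $r_b^*$ is induced by the inclusion of pairs $(\fk\oplus\fl',K\cap L')\subset(\fk\oplus\fl,K\cap L)$.

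In iii), $L_u$ is a torus. Let $T$ be the identity component of $K\cap L$, and let $\chi:L_u\to T$ be a homomorphism which is the identity on $T$. The map $(k,a)\mapsto(k\chi(a)^{-1},aT)$ identifies $(K\times L_u)/T$ with the connected group $K\times(L_u/T)$. The finite group $(K\cap L)/T$ acts on the latter by translations, hence trivially in cohomology.
\end{proof}

\section{Poisson cohomology}\label{sec : Poisson}

\begin{theorem}[Poisson cohomology of semisimple Lie algebras]\label{thm : Poisson}
For every real semisimple Lie algebra $\fg$, Taylor expansion is an isomorphism of graded algebras
\[
\mathrm{T}:\HH(\fg^*,\pi)\diffto\sW(\sH).
\]
\end{theorem}
\begin{proof}
The map $\mathrm{T}$ is injective by Theorem \ref{thm : localization}. We determine its image in three steps.

\vspace{0.1cm}

\noindent\emph{Step One: basic cocycles.} Let $r:p^{-1}(U)\to X$ be a slice retraction, $\alpha\in\HH(A_X)$ and $\varphi\in I(\R^{\ell}\setminus U)$. By Lemma \ref{lem : one leaf}, $\alpha$ is represented by a Nash cocycle $\omega$. By Corollary \ref{cor : jets} ii), the cochain $(\varphi\circ p)\,r^*\omega$ extends by zero to a smooth cochain on $\fg$, flat off $p^{-1}(U)$. It is closed, since $r$ is equivariant and $\varphi\circ p$ is invariant. By Lemma \ref{lem : transitive}, its image under $\mathrm{T}$ is $r^*\alpha\otimes\varphi$. We call such cocycles {\bf basic}.

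\vspace{0.1cm}

\noindent\emph{Step Two: the image lies in $\sW(\sH)$.} We show that the basic cocycles span the cohomology. Take a chain as in Lemma \ref{lem : chain}, and let $c$ be a cocycle which is flat along $p^{-1}(S_{i-1})$. Put $B=S_i\setminus S_{i-1}$. If $B$ misses $p(\fg)$, then $c$ is already flat along $p^{-1}(S_i)$. Otherwise $B\subset p(\fg)$, and Proposition \ref{pro : tube} b) gives a sum $c'$ of basic cocycles, flat along $p^{-1}(S_{i-1})$, with $\mathrm{T}[c-c']=0$ on $B$. By Proposition \ref{pro : step}, $c-c'$ is cohomologous to a cocycle which is flat along $p^{-1}(S_i)$. After $m$ steps nothing is left.

\vspace{0.1cm}

\noindent\emph{Step Three: the image contains $\sW(\sH)$.} Let $a\in\sH(U)$ and $\varphi$ be as in Definition \ref{def : Whitney}. Choose the chain so that $U$ is a union of its pieces. For each piece $B\subset U\cap p(\fg)$, Proposition \ref{pro : tube} a) gives a slice retraction $r_B$ and a class $\alpha_B$, such that $a=r_B^*\alpha_B$ along the connected set $B$.

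Let $U_B\supset B$ be the open set on which these two sections are both defined and equal. It is semialgebraic: since $\sH$ is constant on each piece $B'$, the set $U_B\cap B'$ is a union of connected components of the part of $B'$ on which both are defined.

The sets $U_B$, together with $U\setminus p(\fg)$, form a finite open cover of $U$. By Corollary \ref{cor : jets} iii), $\varphi=\varphi_0+\sum_B\varphi_B$, where $\varphi_B$ is flat off $U_B$ and $\varphi_0$ is flat along $p(\fg)$. Since $\sH$ vanishes off $p(\fg)$,
\[
a\otimes\varphi=\sum_Br_B^*\alpha_B\otimes\varphi_B,
\]
and this lies in the image by Step One.
\end{proof}

\begin{corollary}\label{cor : additive}
For any chain as in Lemma \ref{lem : chain}, and points $b_i\in S_i\setminus S_{i-1}$, the $C^{\infty}(\R^{\ell})$-module $\HH^q(\fg^*,\pi)$ has a finite filtration with quotients
\[
\sH^q_{b_i}\otimes I(S_{i-1})/I(S_i),\qquad i=1,\dots,m.
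\]
It vanishes if $\HH^q(Y_L;\CC)=0$ for the stabilizers $L$ of all points of $\cM$, and is infinite-dimensional otherwise.
\end{corollary}
\begin{proof}
Filter by the vanishing of $\mathrm{T}$ on $S_i$. By Proposition \ref{pro : step}, a class with $\mathrm{T}=0$ on $S_{i-1}$ has a representative which is flat along $p^{-1}(S_{i-1})$. By Proposition \ref{pro : tube}, its expansion along $S_i\setminus S_{i-1}$ lies in the stated space. Every element of that space arises from basic cocycles, because a rapid jet along $S_i\setminus S_{i-1}$ extends as at the end of the proof of Proposition \ref{pro : tube}. The last assertion follows from Theorem \ref{thm : stalks} i).
\end{proof}

The first two examples recover known results.

\begin{example}
If $\fg$ is compact, then $L_u=L=K\cap L$ and $Y_L=K$. So $\sH$ is the constant sheaf on $p(\fg)$ with stalk $\HH(\fg)$. Hence $\HH(\fg^*,\pi)$ is the tensor product of $\HH(\fg)$ with the algebra of Casimir functions, as in \cite{GW}.
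\end{example}

\begin{example}
Let $\fg=\mathfrak{sl}_2(\R)$ and $p=-\det$. The Poincar\'e polynomial of $\sH_b$ is $(1+t)^2$ for $b>0$, it is $2(1+t)$ for $b<0$, and it is $1+t^3$ for $b=0$. Write $I_+$ and $I_-$ for the smooth functions on $\R$ supported in $[0,\infty)$ and in $(-\infty,0]$. Then, as in \cite{MZ1},
\[
\HH^1\simeq I_+^{\oplus2}\oplus I_-^{\oplus2},\qquad\HH^2\simeq I_+,\qquad\HH^3\simeq\R[[s]].
\]
So neither the origin nor the regular leaves can be omitted from Theorem A.
\end{example}

\begin{example}
Let $\fg=\mathfrak{sl}_3(\R)$, and regard $b\in\R^2$ as a characteristic polynomial. Each $X_b$ is a single leaf. Let $D\subset\R^2$ be the open set of polynomials with three distinct real roots. The Poincar\'e polynomial of $\sH_b$ is
\[
(1+t^3)(1+t)^2\ \text{ on }D,\qquad(1+t^3)(1+t^5)\ \text{ at }0,\qquad(1+t^3)(1+t)\ \text{ elsewhere}.
\]
At regular values this is Theorem \ref{thm : stalks} iii). When $b$ has a double root and a simple root, $Y_L$ is a principal $\mathrm{SO}(3)$-bundle over $\mathrm{U}(2)/\mathrm{O}(2)$, which has the real cohomology of a circle. Thus $\HH^2(\fg^*,\pi)$ is isomorphic to the space of smooth functions on $\R^2$ which are flat off $D$. Also $\HH^6=\HH^7=0$, and $\HH^8\simeq\R[[s_1,s_2]]$.
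\end{example}

\begin{example}
Let $\fg$ be complex semisimple, regarded as a real Lie algebra. Each $X_b$ is a single leaf, and $L_u=K_x\times K_x$, with $K_x=K\cap L$ embedded diagonally. The map $[k,a,a']\mapsto(ka^{-1},a'a^{-1})$ identifies $Y_L$ with $K\times K_x$, so
\[
\sH_b\otimes\CC\simeq\HH(K;\CC)\otimes\HH(K_x;\CC).
\]
For $\mathfrak{sl}_n(\CC)$, at a characteristic polynomial whose roots have multiplicities $n_1,\dots,n_k$, the Poincar\'e polynomial is
\[
(1+t)^{-2}\,P_nP_{n_1}\cdots P_{n_k},\qquad P_m=\prod_{i=1}^m(1+t^{2i-1}).
\]
For $n=2$ this gives $\HH^2(\fg^*,\pi)=0$, as in \cite{MZ2}.
\end{example}

\end{document}
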